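\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\OB}{\mathcal O\mathbb B}
\newcommand{\dR}{\mathrm{dR}}
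\newcommand{\pdR}{\mathrm{pdR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rh}{\mathrm{rh}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\proet}{\text{\rm pro\'et}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\isomap}{\xrightarrow{\cong}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\shHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Sol}{\mathcal{S}\mathit{ol}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[A $p$-adic Riemann--Hilbert correspondence]
{A $p$-adic Riemann--Hilbert correspondence for holonomic $\cD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic analogue of the Riemann--Hilbert correspondence of
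Kashiwara and Mebkhout. On a smooth algebraic variety over a $p$-adic field,
regular holonomic complexes are anti-equivalent to uniformly convergent
constructible complexes over the positive almost de Rham period sheaf, provided
that Liouville exponents are excluded on both sides. The solution functor
remains constructible and fully faithful on irregular holonomic complexes, and
uniform convergence characterises regularity. As an application, the connection
attached to a de Rham $\bQ_p$-local system is algebraic and regular even if the
local system has no lattice.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Constructible sheaves}

The complex Riemann--Hilbert correspondence consists of three theorems. First,
the solution complex of a holonomic $\cD$-module is constructible~\cite{Ka75}.
Second, the solution functor is fully faithful on regular holonomic
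complexes~\cite{Ka84,Me}. Third, it reaches every constructible complex, because
every local system on a smooth algebraic variety comes from a connection with
regular singularities~\cite{De}.

Over a $p$-adic field $k$, one takes solutions in period sheaves on the
pro-\'etale site. Scholze~\cite{Sch} embedded connections into
$\bB_{\dR}^+$-local systems. Wiersig obtained fully faithful solution functors
for modules over infinite-order differential operators~\cite{W0} and for
filtered coherent $\cD$-modules~\cite{W}. The latter takes values in modules
over
\[
  \bB:=\bB_{\pdR}^+=\bB_{\dR}^+[\log t].
\]
These results are analogues of the second theorem. They do not describe the
image, and regularity plays no role in them, although \cite[\S1.5]{W} suggests
that it is connected with overconvergence. Moreover, the functor of~\cite{W}
does not produce constructible sheaves. For $\cD/\cD z$ on the affine line it
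gives the cokernel of $z$ on $F_0\OB_{\pdR}$, which modulo $t$ is a polynomial
ring over $\bB/(t,z)$.

We modify the solution functor and prove analogues of all three theorems.

\subsection{Main results}

Let $X$ be a smooth algebraic $k$-variety of dimension $d$. Let $\cP$ be the
sheaf of germs of analytic functions on $X^{\an}\times X^{\an}$ along the
diagonal. Let $\Phi$ be the de Rham functor with coefficients in
$\OB_{\dR}^+[\log t]$; on connections, it is Scholze's functor with $\log t$
adjoined. We put
\[
  \Sol\colon D^b_{\mathrm{hol}}(\cD_X)^{\op}\to D(\bB),\qquad
  M\mapsto\Phi\bigl(R\shHom_{\cD_X}(M,\cP)\bigr).
\]
Here one solves $M$ in the first variable and applies $\Phi$ in the second.

A \emph{local system of weight zero} is a $\bB$-module which is locally of the
form $L\otimes_{\bB_{\dR}^+}\bB$, where $L$ is a $\bB_{\dR}^+$-local system that
is trivial modulo $t$. A bounded complex of $\bB$-modules is
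\emph{constructible} if its cohomology sheaves are such local systems along the
strata of an algebraic stratification (Definition~\ref{def:constructible}).

The subring $A^q\subset B_{\dR}^+$ of power series in $\xi/p^q$ over $\Ainf$
consists of bounded functions on the disc $|\xi|<p^{-q}$ around the de Rham
point of the Fargues--Fontaine curve. We call $L$ \emph{convergent} if there is
one $q$ such that, at every point, the Galois action on the fibre of $L$ is
defined over $A^q$ (Definition~\ref{def:convergent}). A constructible complex is
convergent if the local systems which it induces on the strata are convergent.

We shall see that a convergent local system has exponents at infinity along
every curve, in the sense of Christol--Mebkhout
(Definition~\ref{def:exponents}). As always for $p$-adic differential equations,
Liouville numbers must be avoided. Fix a Galois-stable $\bQ$-subspace
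$\Sigma\subset\overline k$ which contains $\bQ$ and no $p$-adic Liouville
number, such as $\bQ$ or $\overline\bQ$. A subscript $\Sigma$ indicates that all
exponents lie in $\Sigma$. Thus we have the categories
$D^b_{\rh,\Sigma}(\cD_X)\subset D^b_\Sigma(\cD_X)$ of regular holonomic and of
holonomic complexes, and the category $D^b_{\conv,\Sigma}(\bB)$ of convergent
constructible complexes.

\begin{thm}\label{thm:main}
The solution functor is an equivalence of triangulated categories
\[
  \Sol\colon D^b_{\rh,\Sigma}(\cD_X)^{\op}\isomap D^b_{\conv,\Sigma}(\bB).
\]
\end{thm}

No meromorphic structure at the boundaries of the strata is assumed on the
right. It is a consequence of convergence and of the condition on exponents.

Constructibility and full faithfulness do not require regularity. In contrast
with the complex case, an irregular holonomic module is therefore determined by
a constructible complex, without Stokes data.

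\begin{thm}\label{thm:holonomic}
The functor $\Sol$ is fully faithful on $D^b_\Sigma(\cD_X)$. For every
$M\in D^b_\Sigma(\cD_X)$, the following hold.
\begin{enumerate}
\item[(i)] $\Sol(M)$ is constructible.
\item[(ii)] $M$ lies in degrees $\geq0$ if and only if the support of
$H^i\Sol(M)$ has dimension at most $d-i$ for all $i$.
\item[(iii)] $M$ is regular if and only if $\Sol(M)$ is convergent.
\end{enumerate}
\end{thm}

By (ii), the usual support condition defines a perverse $t$-structure on
$D^b_{\conv,\Sigma}(\bB)$, whose heart corresponds under $\Sol[d]$ to regular
holonomic modules. For connections, (iii) holds with no assumption on the
exponents (Corollary~\ref{cor:regular}).

\begin{remark}
Some condition on the exponents is necessary. Let $a\in\bZ_p\setminus\bZ$
satisfy $\liminf_{j\to\infty}|a+j|^{1/j}=0$. Then $z\partial_z+a$ is bijective
on $k[z^{\pm1}]$ but not surjective on $\cO(\mathbb G_m^{\an})$. By
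Lemma~\ref{lem:Phi}, $\Sol$ is not fully faithful on this connection and the
trivial one.
\end{remark}

\subsection{Application: de Rham local systems without lattices}

Diao--Lan--Liu--Zhu~\cite{DLLZ} proved that the connection attached to a de Rham
$\bZ_p$-local system on $X^{\an}$ is algebraic and regular. Their proof starts
by extending the finite covers defined by the lattice across the boundary. Many
$\bQ_p$-local systems, such as those on period domains, have lattices only
locally. For these we obtain the following.

\begin{thm}\label{thm:application}
Let $\bL$ be a de Rham $\bQ_p$-local system on $X^{\an}$. Then the connection
$D_{\dR}(\bL)$ is the analytification of a unique algebraic connection with
regular singularities and rational exponents. In particular,
$H^*_{\dR}(X^{\an},D_{\dR}(\bL))$ is finite-dimensional.
\end{thm}

The Hodge filtration need not be algebraic, as one sees by pulling back the
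Gross--Hopkins local system along a transcendental entire function. The proof of
Theorem~\ref{thm:application} uses the recent preprints~\cite{DMY,Du,GY} to show
that the exponents are rational. The other theorems do not depend on them.

\subsection{Proof of Theorem~\ref{thm:main}}

An estimate involving $b$-functions shows that $\Sol$ turns direct image along
an open immersion into extension by zero. This gives constructibility. It also
reduces full faithfulness to a comparison of algebraic and analytic de Rham
cohomology, which follows from the same estimate.

The Galois action on $L/t^2L$ determines the corresponding connection. If $L$ is
convergent, Tate's normalised traces therefore bound the spectral norm of
$\delta=z\partial_z$ uniformly on all circles mapping to $X^{\an}$. On a
punctured disc, such a bound forces the connection to be a sum of twists of
modules satisfying the Robba condition, so the $p$-adic Fuchs theorem applies.
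To pass from curves to higher dimension, we approximate the projectors onto the
generalised eigenspaces of $\delta$ by polynomials in $\delta$. On long annuli
these converge so quickly that the three circles inequality spreads their
convergence along the boundary divisor. This produces a logarithmic extension,
which is algebraic by GAGA.

\subsection{Comparison with earlier work}

Wiersig's Cauchy theorem~\cite{WC} says that the period solutions of every
connection overconverge locally. Theorem~\ref{thm:holonomic}(iii) identifies
regularity with uniformity of the radius. We do not study the comparison map
$\Xi$ of~\cite[\S1.5]{W} itself, and we do not describe the image of the
irregular complexes. Bhatt--Lurie have announced a functor from constructible
$\bQ_p$-sheaves to filtered $\cD$-modules, see~\cite{Bh}. It is not an
equivalence. See~\cite{ALRS} for a stack-theoretic treatment of Riemann--Hilbert
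functors.

The complexes $R\shHom_{\cD_X}(M,\cP)$ are analytic relatives of Deligne's
discontinuous crystals and of Le Stum's constructible isocrystals~\cite{LS}.
Lemma~\ref{lem:clark} generalises a theorem of Clark~\cite{Cl}. The idea of
controlling essential singularities by $b$-functions is from~\cite{ABW,BB}; see
also~\cite{BW}. For connections, Lemma~\ref{lem:comparison} is the comparison
theorem of Kiehl, Baldassarri and Andr\'e~\cite{Ki,Ba,An}.
Proposition~\ref{prop:disc} uses the methods of~\cite{Ke,Ke15}. Polynomial
projectors like those in \S\ref{ss:extension} were used for isocrystals by
Kedlaya~\cite{Ke07} and Shiho~\cite{Sh}.

\subsection{Ground fields and rings}

The field $k$ is complete and discretely valued, of characteristic zero, and its
residue field $\kappa$ is perfect of characteristic $p$. We put
$k_0=W(\kappa)[1/p]$, $|p|=p^{-1}$ and $\omega=p^{-1/(p-1)}$. For a complete
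extension $F$ of $k$, we write $G_F$ for its absolute Galois group and $C_F$ for
its completed algebraic closure. Put $C=C_k$. The element $\xi$ generates the
kernel of $\theta$ on $\Ainf$.

\subsection{Conventions}

A \emph{connection} is a vector bundle with integrable connection. We write
$z^a$ for the connection $d+a\,dz/z$. The closed disc of radius $\beta$, the
punctured disc, and the annulus $\alpha\leq|z|\leq\beta$ are denoted by
$\bD_\beta$, $\bD_\beta^*$ and $\bD_{[\alpha,\beta]}$. Radii of affinoids lie in
$p^\bQ$. A stratification is a finite partition into smooth connected locally
closed subvarieties, ordered so that the union of each initial segment is open.

\section{Background}

\subsection{Exponents}

The assumption on $\Sigma$ means that $|a-j|^{1/|j|}\to1$ as $|j|\to\infty$ in
$\bZ$, for all $a\in\Sigma$. It implies that for every $a\in\Sigma$ there is
$c>0$ with
\begin{equation}\label{eq:NL}
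  \prod_{-l\leq j\leq l,\ j\neq a}\min(1,|a-j|)\geq c^{\,l}\qquad(l\geq1).
\end{equation}
Indeed, if $j_0\in[-l,l]$ is closest to $a$, then $|a-j|\geq|j-j_0|$, and the
product of the $|j-j_0|$ for $j\neq j_0$ is at least $p^{-2l}$.

Choose a $G_k$-invariant $\bQ$-linear retraction $\overline k\to\bQ$, using the
normalised trace to $k$. The preimage of $[0,1)$ is a Galois-stable set of
representatives of $\overline k/\bZ$. Let $\Sigma_0$ be its intersection with
$\Sigma$.

\begin{defn}
A complex $M\in D^b_{\mathrm{hol}}(\cD_X)$ has \emph{exponents in $\Sigma$} if
the following holds for every morphism $\gamma\colon Y\to X$ from a smooth
connected curve. The generic fibres of the $H^i(L\gamma^*M)$ have formal
(Levelt--Turrittin) exponents in $\Sigma$ at all points of the smooth completion
of $Y$.
\end{defn}

Likewise, $M$ is regular if and only if all these generic fibres have regular
singularities~\cite[\S6.1]{HTT}. It follows from the definition and base change
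that the categories $D^b_\Sigma$ and $D^b_{\rh,\Sigma}$ are triangulated, and
stable under inverse images, tensor products, and direct images $\iota_+$ along
immersions. For every $M$ there is a stratification such that the
$H^i(L\iota^*M)$ are connections for each stratum $\iota\colon S\to X$. We call
it \emph{adapted} to $M$. The complex $M$ is a successive extension of the
$\iota_+\iota^!M$, where $\iota^!=L\iota^*[-\operatorname{codim}S]$.

Let $X_0$ be smooth and affine, and let $z$ be the coordinate on $\bA^1$. Let
$R\subset\cD(X_0\times\bA^1)$ be the noetherian subring generated by
$\cD(X_0)$, $z$ and $\delta=z\partial_z$. The next lemma is proved in
Appendix~\ref{app}.

\begin{lem}\label{lem:b}
Let $N$ be a cohomology module of an object of
$D^b_\Sigma(\cD_{X_0\times\bA^1})$. There are a finitely generated $R$-submodule
$\Lambda\subset N[1/z]$ with $\Lambda[1/z]=N[1/z]$, and a monic $b\in k[T]$ with
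roots in $\Sigma$, such that $b(\delta)\Lambda\subset z\Lambda$.
\end{lem}

\subsection{Differential modules on annuli}\label{ss:annuli}

Let $F_\rho$ be the completion of $C(z)$ for the $\rho$-Gauss norm. A simple
differential module over $F_\rho$ has an intrinsic radius $s\in(0,1]$, and the
spectral norm of $\delta$ on it satisfies
$\max(1,|\delta|_{\mathrm{sp}})=\max(1,\omega/s)$. The \emph{radii}
$s_1\leq\dots\leq s_n$ of a module of dimension $n$ are those of its simple
factors, repeated according to dimension. The condition $s_1\geq s$ is stable
under duals and tensor products. A connection on an open annulus or punctured
disc satisfies the \emph{Robba condition} if its radii equal $1$ for all $\rho$.
We use the following results from~\cite{Ke}.

\begin{enumerate}
\item[(a)] (Theorem 6.5.3.) Suppose that a module is defined by a monic operator
$P(\delta)$. The spectral norms $>1$ of its simple factors are the absolute
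values $>1$ of the roots of the polynomial $P$, with multiplicities.
\item[(b)] (Theorem 10.5.1.) Let $\varphi(z)=z^{p^m}$. The radii of $V$
determine those of $\varphi_*V$. The latter has a radius $\geq\omega$ if and
only if $V$ has a radius $\geq\omega^{1/p^m}$.
\item[(c)] (Theorem 11.3.2.) On an annulus, $-\log(s_1\cdots s_i)$ is a convex,
piecewise affine function of $-\log\rho$, with slopes in $\frac1{n!}\bZ$.
\item[(d)] (Theorem 12.4.2.) A connection on an open annulus whose radii are
independent of $\rho$ has a unique direct sum decomposition by radii.
\item[(e)] (Theorem 13.6.1, due to Christol--Mebkhout~\cite{CM}.) A connection
satisfying the Robba condition on an open annulus has exponents in $\bZ_p^n$ on
every closed subannulus of positive width. Suppose that one such exponent has
non-Liouville differences. Then the connection has a basis on which $\delta$
acts by a constant matrix, whose eigenvalues are the entries of the exponent
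modulo $\bZ$.
\end{enumerate}

By (b), $z^a$ has radius $\geq\omega^{1/p^m}$ if and only if
$a\in\bZ+p^m\cO_C$.

We also use the Cauchy theorem with parameters. Let $V$ be affinoid and let $E$
be a connection on $V\times\bD_1^m$ relative to $V$. Then $E$ is canonically the
pullback of $E|_{V\times0}$ near $V\times0$, and the germ of its relative de
Rham complex along $V\times0$ resolves $E|_{V\times0}$. Smooth closed
subvarieties locally have neighbourhoods of this product
form~\cite[Theorem~1.18]{Ki}.

\subsection{Period sheaves}

Let $V$ be a smooth rigid-analytic $k$-variety and let
$\nu\colon V_{\proet}\to V_{\et}$ be the projection. We use the sheaves
of~\cite[\S6]{Sch}, with the corrections of the erratum. The variable $\log t$
satisfies $\sigma(\log t)=\log t+\log\chi_{\mathrm{cycl}}(\sigma)$. Put
$\OB:=\OB_{\dR}^+[\log t]$. Tensor products are not completed, and we often omit
$\nu^{-1}$.

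\begin{lem}\label{lem:coh}
We have $R\nu_*\gr^i\OB_{\dR}^+=0$ for $i>0$, and $\cO\isomap R\nu_*\OB$.
\end{lem}

\begin{proof}
We compute on a small affinoid $V$ with a toric chart. By
\cite[Proposition~6.16]{Sch}, $\gr^i\OB_{\dR}$ has no cohomology for $i\neq0$.
For $i=0$ its cohomology is $\cO(V)$ in degree $0$ and
$\cO(V)\log\chi_{\mathrm{cycl}}$ in degree $1$. For $i\geq0$, the quotient
$\gr^i\OB_{\dR}/\gr^i\OB_{\dR}^+$ has an increasing exhaustive filtration with
graded pieces $\Sym^{i+m}\Omega^1\otimes\widehat\cO(-m)$, $m\geq1$
\cite[Corollaries~6.14 and 6.15]{Sch}. The geometric cohomology of these pieces
involves only negative Tate twists, so they are acyclic by Tate's theorem. This
proves the first claim.

The filtration on $\OB_{\dR}^+$ is complete, and its graded pieces are acyclic
on affinoid perfectoids. By \cite[Lemma~3.18]{Sch}, $\OB_{\dR}^+$ therefore has
the same cohomology as $\gr^0\OB_{\dR}$. Now filter $\OB$ by the degree in
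$\log t$, as in \cite[Proposition~3.1]{W}. The connecting map sends
$f(\log t)^m$ to a class with leading term
$mf\log\chi_{\mathrm{cycl}}\cdot(\log t)^{m-1}$. By induction, each step has
$H^0=\cO(V)$ and no cohomology above degree $1$, and the transition maps on
$H^1$ vanish. Pass to the colimit.
\end{proof}

Let $\cD_V$ be the sheaf of finite-order differential operators on $V_{\et}$,
and let $\cA=\OB\otimes_\cO\cD_V$, a sheaf of $\bB$-algebras. The de Rham
functor is
\[
  \Phi\colon D(\cD_V)\to D(\bB),\qquad
  N\mapsto R\shHom_\cA(\OB,\OB\otimes^L_\cO N).
\]
For a connection $E$, put $L(E)=(E\otimes\OB_{\dR}^+)^{\nabla=0}$. By
\cite[Corollary~6.13 and Theorem~7.2]{Sch}, this is a $\bB_{\dR}^+$-local system
with reduction $E\otimes\widehat\cO$, and
\begin{equation}\label{eq:counit}
  \Phi(E)=L(E)\otimes_{\bB_{\dR}^+}\bB,\qquad
  \OB\otimes_\bB\Phi(E)\isomap\OB\otimes_\cO E.
\end{equation}

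\begin{lem}\label{lem:Phi}
Let $E$ be a connection, and let $N\in D^b(\cD_V)$ satisfy
$N\isomap R\nu_*(\OB\otimes^L_\cO N)$; for instance, $N$ may be a connection.
Then $\Phi$ induces an isomorphism
$R\Hom_{\cD_V}(E,N)\isomap R\Hom_\bB(\Phi E,\Phi N)$.
\end{lem}

\begin{proof}
The functor $\OB\otimes^L_\cO-$ is left adjoint to $R\nu_*$, and the unit is
invertible on $N$. The functor $R\shHom_\cA(\OB,-)$ is right adjoint to
$\OB\otimes^L_\bB-$, and the counit is invertible on $\OB\otimes E$
by~\eqref{eq:counit}. Thus both sides identify with
$R\Hom_\cA(\OB\otimes E,\OB\otimes^LN)$.
\end{proof}

A $\bB$-module is a \emph{local system of weight zero} if, locally on
$V_{\et}$, it equals $L\otimes_{\bB_{\dR}^+}\bB$ for a $\bB_{\dR}^+$-local
system $L$ with $L\otimes\widehat\cO\cong\widehat\cO^n$.

\begin{lem}\label{lem:lisse}
The functor $\Phi$ is an equivalence from connections to local systems of weight
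zero.
\end{lem}

\begin{proof}
It is fully faithful by Lemma~\ref{lem:Phi}, so the remaining assertion is
local. For $L$ as above, the graded pieces of $L\otimes\OB_{\dR}^+$ are
$(\gr^i\OB_{\dR}^+)^n$. By the proof of Lemma~\ref{lem:coh},
$E:=\nu_*(L\otimes\OB_{\dR}^+)$ maps isomorphically to
$\nu_*\widehat\cO^n=\cO^n$. The horizontal map
$E\otimes\OB_{\dR}^+\to L\otimes\OB_{\dR}^+$ is an isomorphism modulo
$\ker\theta$, and hence an isomorphism. Thus $L=L(E)$.
\end{proof}

In particular, a local system of weight zero determines $L$.

Let $x\in V(F)$ for a complete extension $F$ of $k$. The fibre $L(E)_x$ is a
free $B_{\dR}^+(C_F)$-module with a continuous semilinear $G_F$-action. To
describe it, choose \'etale coordinates $y_i$ near $x$ and lifts
$\tilde y_i\in B_{\dR}^+(C_F)$ of the $y_i(x)$. For a local section $e$ of $E$,
the Taylor series
$\tilde e=\sum_\alpha\partial^\alpha e\otimes(\tilde y-y)^\alpha/\alpha!$ is
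horizontal. On functions, $f\mapsto\tilde f$ is a homomorphism to
$B_{\dR}^+(C_F)$ lifting $x$. The map $e\mapsto\tilde e$ is linear over this
homomorphism and sends a basis of $E$ to a basis of $L(E)_x$. Evaluating
$\sigma(\tilde e)$ at $y=\tilde y$ gives
\begin{equation}\label{eq:taylor}
  \sigma(\tilde e)=\sum_\alpha
  \frac{(\sigma\tilde y-\tilde y)^\alpha}{\alpha!}\,
  \widetilde{\partial^\alpha e}\qquad(\sigma\in G_F).
\end{equation}

\subsection{Constructible sheaves}

Take $V=X^{\an}$. Let $S\subset X$ be locally closed and let $\cG$ be a sheaf on
$V_{\et}$ or $V_{\proet}$. We write $\cG_S$ for the tensor product of $\cG$ with
the extension by zero of the constant sheaf $\bZ$ on $S^{\an}$. This functor is
exact and commutes with $\Phi$. For bounded below complexes,
\begin{equation}\label{eq:support}
  R\nu_*(\cG_S)=(R\nu_*\cG)_S.
\end{equation}
To see this, we may assume that $S$ is open, and must show that the left side
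vanishes outside $S^{\an}$. On an affinoid, $S^{\an}$ is the union of open sets
$S_m=\{\max_i|f_i|\geq p^{-m}\}$. Each $\cG_{S_m}$ vanishes near the complement
of $S^{\an}$, and $R^i\nu_*$ commutes with filtered colimits.

\begin{defn}\label{def:constructible}
Let $\iota\colon S\to X$ be a smooth locally closed subvariety. A $\bB$-module
$\cF$ is \emph{lisse along $S$} if, \'etale locally around every point of
$S^{\an}$, we have $\cF_S\cong\cG_S$ for a local system $\cG$ of weight zero. A
bounded complex is \emph{constructible} if its cohomology sheaves are lisse
along all strata of some stratification. We use the same terms for
$\cD_{X^{\an}}$-modules, with a connection in place of $\cG$.
\end{defn}

For connections $E_1,E_2$ defined near a point of $S^{\an}$, we have, near that
point,
\[
  \nu_*\shHom_\bB(\Phi(E_1)_S,\Phi(E_2)_S)
  =\shHom_\nabla(E_1,E_2)_S
  =\iota_*\shHom_\nabla(\iota^*E_1,\iota^*E_2).
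\]
The first equality follows from~\eqref{eq:support} and Lemma~\ref{lem:Phi}, and
the second from the Cauchy theorem. Thus, if $\cF$ is lisse along $S$ and
locally $\cF_S\cong\Phi(E)_S$, the $\iota^*E$ glue to a connection $E_S(\cF)$ on
$S^{\an}$. \emph{This connection determines $\cF_S$ up to isomorphism.} We call
$\Phi(E_S(\cF))$ the local system induced by $\cF$ on $S$.

\begin{lem}\label{lem:Phi-constructible}
Let $N\in D^b(\cD_{X^{\an}})$ be constructible. Then $\Phi(N)$ is constructible,
$H^i\Phi(N)=\Phi(H^iN)$, and $N$ satisfies the hypothesis of
Lemma~\ref{lem:Phi}.
\end{lem}

\begin{proof}
All functors involved commute with $(-)_S$, so we may check the assertions after
applying $(-)_S$ for a stratum $S$, locally around $S^{\an}$. They then follow
from the case of a connection.
\end{proof}

\section{Key technical computations}

\subsection{Formal and convergent solutions}

Keep the notation of Lemma~\ref{lem:b} and put $D=\cD(X_0\times\bA^1)$. Let $B$
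be a Banach space on which $\cD(X_0)$ acts by bounded operators. Write $B\{z\}$
for the power series converging on some disc, and $B\{z^{\pm1}\}$ for the
Laurent series converging on some punctured disc.

\begin{lem}\label{lem:clark}
Let $N$ be as in Lemma~\ref{lem:b}. Then $R\Hom_D(N,-)$ vanishes on
$B[[z]]/B\{z\}$ and on $B\{z^{\pm1}\}/B\{z\}[1/z]$. If $z$ acts bijectively on
$N$, it also vanishes on $B\{z\}$.
\end{lem}

\begin{proof}
The element $z$ acts bijectively on the two quotients, and $R[1/z]=D[1/z]$. We
may therefore replace $R\Hom_D(N,-)$ by $R\Hom_R(\Lambda,-)$. Choose $m\geq1$
such that all integer roots of $b$ lie in $(-m,m)$. It suffices to prove
vanishing on the four $R$-modules
\[
  z^mB[[z]],\quad z^mB\{z\},\quad
  B\{z^{\pm1}\}/z^{-m}B\{z\},\quad B\{z\}[1/z]/z^{-m}B\{z\}.
\]
The first two consist of series in degrees $l\geq m$, with arbitrary and with at
most exponential growth. The last two consist of series in degrees $l<-m$, with
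superexponential decay and with finite support. Each is preserved by any
operator with the following property, where $|l|$ is the real absolute value:
\begin{itemize}
\item[$(*)$] the component $Bz^l\to Bz^{l'}$ vanishes for $l'<l$, and has norm
at most $c^{\max(|l|,|l'|)}$ otherwise, for some constant $c$.
\end{itemize}

Resolve $\Lambda$ by finite free $R$-modules and apply $\Hom_R$ into one of the
four modules. The differentials are matrices $d=d_0+d_+$, where $d_0$ has
entries in $\cD(X_0)[\delta]\cong R/zR$ and $d_+$ has entries in $zR$. As
$\Lambda$ has no $z$-torsion, the resolution reduces to a free resolution of
$\Lambda/z\Lambda$. The central element $b(\delta)$ of $R/zR$ kills this module.
Hence $d_0h+hd_0=b(\delta)$ for matrices $h$ over $\cD(X_0)[\delta]$.

The operator $H=h\,b(\delta)^{-1}$ satisfies $(*)$ by~\eqref{eq:NL}, and
\[
  dH+Hd=1+\psi,\qquad\psi=d_+H+Hd_+.
\]
Fix a cohomological degree and put $\beta_l=\max(1,|b(l)|^{-1})$. The operator
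$\psi$ strictly raises the degree in $z$. Its component from degree $l$ to
degree $l'$ has norm at most $c\beta_l\beta_{l'}$, with $c\geq1$ independent of
$l$ and $l'$. The corresponding component of $\sum_n(-\psi)^n$ is a sum over
strictly increasing chains from $l$ to $l'$, so its norm is at most
$c^{\,l'-l}\prod_{j=l}^{l'}\beta_j^2$. By~\eqref{eq:NL}, $\sum_n(-\psi)^n$
satisfies $(*)$. The null-homotopic map $1+\psi$ is thus bijective, and the
complex is acyclic.

Finally, $B[[z]]=\Hom_{\cD(X_0)}(D/zD,B)$, and $D/zD$ is free over $\cD(X_0)$.
Hence $R\Hom_D(N,B[[z]])=R\Hom_{\cD(X_0)}(D/zD\otimes^L_DN,B)$. This vanishes if
$z$ acts bijectively on $N$, which gives the last assertion.
\end{proof}

\subsection{Convergence and regularity}

For $q\geq0$ and a complete extension $F$ of $k$, put
\[
  A^q:=\Bigl\{\sum_{m\geq0}a_m(\xi/p^q)^m:\ a_m\in\Ainf(C_F)\Bigr\}
  \subset B_{\dR}^+(C_F).
\]
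This is a $G_F$-stable subring. It is $(\xi/p^q)$-adically complete, with
$A^q/(\xi/p^q)=\cO_{C_F}$.

\begin{defn}\label{def:convergent}
Let $E$ be a connection of rank $n$ on a smooth rigid-analytic variety $V$.
\begin{enumerate}
\item[(i)] The local system $\Phi(E)$ is \emph{convergent} if there is $q$ with
the following property. For all $F$ and all $x\in V(F)$, the fibre $L(E)_x$ has
a basis in which $G_F$ acts by matrices in $\GL_n(A^q)$.
\item[(ii)] The connection $E$ is \emph{bounded} if there is $c_0\geq1$ with the
following property. For every complete algebraically closed extension $K$ of $k$
and every $\gamma\colon\Sp K\langle z^{\pm1}\rangle\to V$, the spectral norm of
$\delta$ on the fibre of $\gamma^*E$ at the Gauss point is at most $c_0$.
\end{enumerate}
\end{defn}

Both conditions are preserved by pullback.

\begin{lem}\label{lem:ax}
Let $E_F$ be an $F$-vector space of dimension $n$, and let $\|\cdot\|$ be a
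$G_F$-invariant norm on $E_F\otimes C_F$. Then $E_F$ has a basis such that
$\max_i\|a_ie_i\|\leq c\,\|\sum_ia_ie_i\|$ for all $a_i\in C_F$, where $c$
depends only on $p$ and $n$.
\end{lem}

\begin{proof}
Suppose that $e_1,\dots,e_{i-1}$ satisfy the inequality with constant $c\geq1$.
Let $e\in E_F$ have distance $\mu>0$ from their $C_F$-span, and choose $a_j$
with $\|e-\sum a_je_j\|\leq2\mu$. Invariance gives
$\|(\sigma a_j-a_j)e_j\|\leq2c\mu$ for all $\sigma$. By Ax's theorem~\cite{Ax},
there are $b_j\in F$ with $\|(a_j-b_j)e_j\|\leq2p^3c\mu$. Then
$e_i=e-\sum b_je_j$ has norm at most $2p^3c\mu$, and $e_1,\dots,e_i$ satisfy the
inequality with constant $2p^3c^2$.
\end{proof}

\begin{prop}\label{prop:conv-bounded}
If $\Phi(E)$ is convergent, then $E$ is bounded.
\end{prop}

\begin{proof}
Fix $K$ and $\gamma$. Let $F$ be the completion of $K(z)$ for the Gauss norm,
$x\in V(F)$ the resulting point, $E_F$ the fibre of $E$, and $L=L(E)_x$. The
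group $G_F$ fixes $t$. We recover the action of $\delta$ on $E_F$ from $L/t^2L$.

\emph{Step 1: a trace.} Let $F_\infty$ be the completion of $F(z^{1/p^\infty})$.
It is perfectoid, and the $z^a$ with $a\in\bZ[1/p]\cap[0,1)$ form an orthonormal
basis over $F$. Let $\sigma_0$ be the generator of $G_F/G_{F_\infty}=\bZ_p(1)$
corresponding to $t$. The group $H^1(G_{F_\infty},\cO_{C_F})$ is killed by $p$.
Hence a continuous cocycle $u\colon G_F\to C_F$ is cohomologous to a cocycle
$u'\colon\bZ_p(1)\to F_\infty$ with $\sup|u'|\leq p\sup|u|$. Let $\tau(u)$ be
the coefficient of $z^0$ in $u'(\sigma_0)$. That coefficient vanishes on
$(\sigma_0-1)F_\infty$. We obtain an $F$-linear map
\[
  \tau\colon H^1(G_F,C_F)\to F,\qquad|\tau(u)|\leq p\sup|u|.
\]

\emph{Step 2: the connection.} The exact sequence
$0\to L/t\xrightarrow{t}L/t^2\to L/t\to0$ gives a connecting map
$\cl\colon E_F\to E_F\otimes_FH^1(G_F,C_F)$. We claim that
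$(1\otimes\tau)\circ\cl=\delta$. For the trivial connection, $\tau\circ\cl$ is a
derivation of $F$. It kills $K$, because elements of $K$ have invariant lifts.
It is bounded, because $\cO_F$ lifts to $\Ainf$. The lift $[z^\flat]$ shows that
it sends $z$ to $z$. Thus it equals $\delta$. In general, both maps satisfy the
Leibniz rule, so it suffices to compare them on a local section $e$ of $E$.
By~\eqref{eq:taylor}, $\cl(e)=\sum_i\partial_ie\otimes\cl(y_i(x))$. Applying
$\tau$ gives $\sum_i\delta(\gamma^*y_i)\,\partial_ie=\delta(\gamma^*e)$.

\emph{Step 3: the estimate.} Let $\Lambda\subset L$ be the $A^q$-span of a basis
as in Definition~\ref{def:convergent}. Its image in $L/t=E_F\otimes C_F$ is the
unit ball of an invariant norm. If $e\in E_F$ has norm at most $1$, lift it to
$\lambda\in\Lambda$. Then $\sigma\lambda-\lambda\in(\xi/p^q)\Lambda$. Since
$|\theta(\xi/t)|=\omega^{-1}\leq p$, the class $\cl(e)$ is represented by a
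cocycle of norm at most $p^{q+1}$. Computing $1\otimes\tau$ in the basis of
Lemma~\ref{lem:ax} gives $\|\delta e\|\leq c\,p^{q+2}$. This bounds the operator
norm of $\delta$ independently of $K$ and $\gamma$.
\end{proof}

\begin{prop}\label{prop:reg-conv}
If $E$ is a regular connection on $X$, then $\Phi(E^{\an})$ is convergent.
\end{prop}

\begin{proof}
Choose a smooth compactification $\overline X$ with strict normal crossings
boundary, and a logarithmic extension $\overline E$ of $E$~\cite{De}. It exists
over $k$, because $\overline k/\bZ$ has a Galois-stable set of representatives.
Cover $\overline X$ by affine charts $\Spec B$ on which $\overline E$ is free,
with \'etale coordinates $y$ such that the boundary is $y_1\cdots y_r=0$. As $B$
is \'etale over $k_0[y]$, we can write
\[
  B=k_0[y,w_1,\dots,w_m]/(g_1,\dots,g_m),\qquad
  J=(\partial g_i/\partial w_j)\in\GL_m(B).
\]
The space $\overline X^{\an}$ is quasi-compact. After rescaling, it is covered
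by finitely many of the sets $\{|y_i|\leq1,\ |w_j|\leq1\}$, and the $g_i$ have
coefficients in $W(\kappa)$. It suffices to treat the points $x$ of $X^{\an}$ in
one such set. Let $B^\circ\subset B$ be the image of $W(\kappa)[y,w]$, and let
$E^\circ$ be the $B^\circ$-span of a basis of $\overline E$. Choose $N\geq1$
such that $p^NJ^{-1}$ has entries in $B^\circ$ and the operators
$p^Ny_i\partial_i$ preserve $B^\circ$ and $E^\circ$. We show that $q=2N$ works.

Take $\tilde y_i=[y_i(x)^\flat]$, and lift $w(x)$ to a tuple $w'$ in $\Ainf$. At
$(\tilde y,w')$ we have $g\equiv0$ and $JJ'\equiv p^N$ modulo $\xi$, for some
matrix $J'$ over $\Ainf$. Hence $p^NJ^{-1}$ has entries in $A^q$. The equation
$g(\tilde y,w'+p^Nv)=0$ takes the form
\[
  v=-p^NJ^{-1}\bigl(p^{-2N}g(\tilde y,w')+h(v)\bigr),
\]
where $h$ has coefficients in $\Ainf$ and only terms of degree at least $2$.
Iteration gives a solution with entries in $(\xi/p^q)A^q$. By uniqueness of
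lifts along \'etale maps, $\tilde w=w'+p^Nv$. Thus $\tilde f\in A^q$ for all
$f\in B^\circ$.

We have $\sigma\tilde y_i-\tilde y_i\in\tilde y_i\,\xi\Ainf$,
$y^\alpha\partial^\alpha E^\circ\subset p^{-N|\alpha|}E^\circ$ and
$p^{|\alpha|}/\alpha!\in\bZ_p$. For $e\in E^\circ$, the term of index $\alpha$
in~\eqref{eq:taylor} therefore has coordinates in $(\xi/p^q)^{|\alpha|}A^q$. So
the matrix of $\sigma$ lies in $1+(\xi/p^q)M_n(A^q)\subset\GL_n(A^q)$.
\end{proof}

\begin{cor}\label{cor:regular}
For an algebraic connection $E$ on $X$, the following are equivalent: $E$ is
regular; $\Phi(E^{\an})$ is convergent; $E^{\an}$ is bounded.
\end{cor}

\begin{proof}
It remains to show that an irregular $E$ is not bounded. Restrict to a curve
with an irregular point $z=0$, and choose a cyclic vector with monic operator
$P(\delta)$. By Fuchs' criterion, some coefficient of $P$ has a pole. By
\S\ref{ss:annuli}(a), the spectral norm of $\delta$ on the circle $|z|=\rho$
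tends to infinity as $\rho\to0$.
\end{proof}

\subsection{Bounded connections on a punctured disc}

\begin{prop}\label{prop:disc}
Let $E$ be a bounded connection on a punctured disc over $C$. On a smaller
punctured disc, $E=\bigoplus_\lambda z^\lambda\otimes E_\lambda$, where the
$\lambda\in C$ are distinct modulo $\bZ_p$ and the $E_\lambda$ satisfy the Robba
condition.
\end{prop}

\begin{proof}
Let $a\in C$. If $|a|>c_0$, all radii of $E\otimes z^{-a}$ equal $\omega/|a|$.
Otherwise they are at least $\omega/c_0$, so the functions in
\S\ref{ss:annuli}(c) are bounded uniformly in $a$. Being convex on a half-line,
they are non-increasing, and their nonzero slopes are at most $-1/n!$. Thus,
after one shrinking of the disc, \emph{the radii of every twist
$E\otimes z^{-a}$ are independent of $\rho$}. By continuity of the radii, this
property passes to direct summands. By \S\ref{ss:annuli}(d) and induction on the
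rank, it suffices to find a twist which has $1$ among its radii.

Fix $m$ and let $w=\varphi(z)=z^{p^m}$. Choose a cyclic vector for $\varphi_*E$
over the meromorphic functions on a closed annulus, with monic operator
$P(w\partial_w)$. On a concentric subannulus, the coefficients of $P$ are
Laurent series. Their constant terms form a monic polynomial over $C$. Let $a$
be one of its roots. The module
\[
  \varphi_*E\otimes w^{-a}=\varphi_*(E\otimes z^{-p^ma})
\]
is defined by $P(w\partial_w+a)$, and its radii are constant by
\S\ref{ss:annuli}(b). If they were all less than $\omega$, then
\S\ref{ss:annuli}(a) would show that the Gauss norms of the Laurent series
$P(a)$ are nonzero and constant on an interval. This is impossible, since its
constant term is zero. By \S\ref{ss:annuli}(b), we have found $a_m=p^ma$ such
that $E\otimes z^{-a_m}$ has a radius $\geq\omega^{1/p^m}$.

Fix $\rho$. There is a simple factor $V$ of $E\otimes F_\rho$ such that
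$V\otimes z^{-a_m}$ has radius $\geq\omega^{1/p^m}$ for infinitely many $m$. For
two such indices $m<m'$, the module $z^{a_m-a_{m'}}$ embeds in
$(V\otimes z^{-a_m})^\vee\otimes(V\otimes z^{-a_{m'}})$. Hence
$a_m-a_{m'}\in\bZ+p^m\cO_C$. After changing these $a_m$ by integers, they
converge to some $\lambda$ with $\lambda\equiv a_m$ modulo $p^m$. Then
$V\otimes z^{-\lambda}$ has radius $\geq\omega^{1/p^m}$ for infinitely many $m$,
so it has radius $1$.
\end{proof}

\begin{defn}\label{def:exponents}
In Proposition~\ref{prop:disc}, $E$ has \emph{exponents in $\Sigma$} if each
$E_\lambda$ has, on some closed subannulus of positive width, an exponent
$(a_i)$ with $\lambda+a_i\in\Sigma$ for all $i$. A bounded connection on
$X^{\an}$ has exponents in $\Sigma$ if this holds at every point at infinity of
every smooth algebraic curve mapping to $X$. Through
Proposition~\ref{prop:conv-bounded}, the definition applies to convergent local
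systems.

Let $D^b_{\conv,\Sigma}(\bB)\subset D(\bB)$ be the full subcategory of
constructible complexes such that, for some stratification, the local systems
induced by the cohomology sheaves on the strata are convergent with exponents in
$\Sigma$.
\end{defn}

\subsection{Logarithmic extensions}\label{ss:extension}

In this subsection, points, neighbourhoods and boundaries of analytic spaces are
taken in the sense of Berkovich. Let $Q\in k[T]$ be monic with roots in
$\Sigma_0$, so that the polynomials $Q(T-j)$, $j\in\bZ$, are pairwise coprime.
Consider a connection on the product of a smooth space $W$ with a disc,
punctured disc or annulus. It is \emph{$Q$-split} if it is the pullback of a
vector bundle $N$ on $W$, with $\delta=z\partial_z+\varrho$ for an endomorphism
$\varrho$ of $N$ satisfying $Q(\varrho)=0$. Then $N=\ker Q(\delta)$. In
particular, splittings are unique, they glue, and $N$ is stable under the
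connection along $W$. We say \emph{split} if $Q$ is not specified.

Let $P_l\in k[T]$ be the polynomial of degree less than $(2l+1)\deg Q$ with
\[
  P_l\equiv1\bmod Q(T),\qquad
  P_l\equiv0\bmod Q(T-j)\quad(-l\leq j\leq l,\ j\neq0).
\]
It is the product of these $Q(T-j)$, multiplied by the inverse of that product
in $k[T]/Q$. The elements $Q(T-j)$ of $k[T]/Q$ are bounded and have determinant
$\prod(a-a'-j)$, where $a,a'$ run over the roots of $Q$. By Cramer's rule
and~\eqref{eq:NL}, the coefficients of $P_l$ grow at most exponentially in $l$.
Hence, for every $c_0$ there is $c_1=c_1(Q,c_0)\geq1$ such that
\begin{equation}\label{eq:growth}
  \|P_l(\delta)\|=O(c_1^l)
\end{equation}
for every bounded operator $\delta$ on a Banach space with spectral norm at most
$c_0$. The implied constant may depend on the operator.

We always take $c_0\geq1$ at least as large as the roots of $Q$. Let
$e=\sum z^je_j$, with $e_j\in N$, be a section of a $Q$-split module on
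$W\times\bD_{[\alpha,\beta]}$, with $W$ affinoid. Then $P_l(\delta)e-e_0$ has no
terms of degree between $-l$ and $l$. So for $\mu>1$,
\begin{equation}\label{eq:decay}
  \|P_l(\delta)e-e_0\|=O\bigl((c_1/\mu)^l\bigr)\quad
  \text{on }W\times\bD_{[\mu\alpha,\beta/\mu]}.
\end{equation}

\begin{lem}\label{lem:split}
Let $W$ be a smooth affinoid and let $\mu>c_1$.
\begin{enumerate}
\item[(i)] A connection $E$ on $W\times\bD_{[\alpha,\beta]}$ which is generated
by sections killed by $Q(\delta)$ is $Q$-split on
$W\times\bD_{[\mu\alpha,\beta/\mu]}$.
\item[(ii)] Let $\overline E$ be a connection on $W\times\bD_\beta$ with a
logarithmic pole along $z=0$. Suppose that $Q$ kills the residue and that
$\delta$ has spectral norm at most $c_0$ on global sections. Then $\overline E$
is $Q$-split on $W\times\bD_{\beta/\mu}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The generators give a $\delta$-equivariant surjection onto $E$ from the
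pullback of $N'=(\cO(W)[T]/Q)^m$. Let $e=\sum z^je_j$ lie in its kernel, and
apply~\eqref{eq:decay} to $z^{-j}e$. Since the kernel is closed and
$\delta$-stable, $e_j$ lies in it over the smaller annulus. There, the kernel is
the pullback of the submodule $N''\subset N'$ generated by all such $e_j$. So
$E$ is the pullback of $N'/N''$, which is locally free because $E$ is.

(ii) The operator $Q(\delta-j)$ maps $z^j\overline E$ into
$z^{j+1}\overline E$. Hence $(P_{l+1}-P_l)(\delta)$ has image in
$z^{l+1}\overline E$. By~\eqref{eq:growth}, $P_l(\delta)e$ converges on
$W\times\bD_{\beta/\mu}$ for every global section $e$. The limit is congruent to
$e$ modulo $z$, and vanishes if $e\in z\overline E$. This gives a
$\delta$-equivariant map from the pullback of $\overline E/z\overline E$ to
$\overline E$, which is the identity along $z=0$. On every fibre disc, its
determinant is a nonzero solution of a first-order differential equation without
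singularities. So the determinant has no zeros.
\end{proof}

Let $E$ be a connection on $W\times\bD_1^*$, bounded with constant $c_0$, where
$W$ is affinoid. The norm on its sections over $W\times\bD_{[\alpha,\beta]}$ is
computed at finitely many Shilov points. After extension of scalars, each is the
Gauss point of a circle in the $z$-direction. Thus $\delta$ has spectral norm at
most $c_0$ on these sections, for all $\alpha$ and $\beta$. The same holds for
the sections of a logarithmic extension over $W\times\bD_\beta$.

\begin{lem}\label{lem:hartogs}
Let $W$ be smooth without boundary, and let $E$ be a bounded connection on
$W\times\bD_1^*$. Suppose that $E$ has exponents in $\Sigma$ on
$\{w\}\times\bD_1^*$ for every classical point $w$. Then every point of $W$ has
an affinoid neighbourhood $W'$ such that $E$ is split on $W'\times\bD_\beta^*$
for some $\beta$.
\end{lem}

\begin{proof}
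\emph{Step 1: near a classical point $w$.} We work over $C$. By
Proposition~\ref{prop:disc} and \S\ref{ss:annuli}(e), $E$ has a constant matrix
on some $\{w\}\times\bD_\beta^*$. Multiplying generalised eigenvectors by powers
of $z$ moves the eigenvalues into $\Sigma_0$, so $E$ is split there. Identify a
neighbourhood of $w$ with a unit polydisc with coordinates $u_i$. As above, the
operators $u_i\partial_{u_i}$, and hence the $\partial_{u_i}$, have spectral
norm at most $c_0$ over every closed annulus. The Taylor series in $u$ therefore
converges on a polydisc independent of the annulus. So $E$ is split on the
product of this polydisc with $\bD_\beta^*$.

\emph{Step 2: three circles.} Let $x\in W$. Choose a connected affinoid $W_1$
with $x$ in its interior, and a Noether normalisation
$\pi\colon W_1\to\bD_1^m$, which is finite and flat. The point $\pi(x)$ reduces
to a closed point. After composing with monic polynomials in the coordinates, we
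may assume that $|\pi(x)|<s<1$. Put $W_r=\pi^{-1}(\bD_r^m)$. Let $f$ be a
function on $W_1\times\bD_{[\alpha,\beta]}$. Its supremum over
$W_r\times\bD_{[\alpha,\beta]}$ is $\max_i|a_i|_r^{1/i}$, where the $a_i$ are
the coefficients of its characteristic polynomial under $\pi$. The logarithm of
this supremum is therefore convex in $\log r$. We apply this to sections of $E$
by embedding $E$ as a direct summand of a free module.

By Step 1 at the points of $\pi^{-1}(0)$, there are $s_0<s$, $\beta$ and $Q$ such
that $E$ is $Q$-split on $W_{s_0}\times\bD_\beta^*$ over $C$. Write
$s=s_0^\eta$, and choose $\mu$ with $\mu^\eta>c_1$. Let $\alpha$ be small, put
$I=\bD_{[\mu\alpha,\beta/\mu]}$, and let $e$ be a section of $E$ on
$W_1\times\bD_{[\alpha,\beta]}$. By~\eqref{eq:growth} and~\eqref{eq:decay}, the
section $(P_{l+1}-P_l)(\delta)e$ is $O(c_1^l)$ on $W_1\times I$ and
$O((c_1/\mu)^l)$ on $W_{s_0}\times I$. By convexity, it is
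$O((c_1/\mu^\eta)^l)$ on $W_s\times I$. Thus $P_l(\delta)e$ converges on
$W_s\times I$, and the limit restricts to $e_0$ over $W_{s_0}$.

\emph{Step 3: conclusion.} Every connected component of $W_s$ surjects onto
$\bD_s^m$, so it meets $W_{s_0}$. Hence the limits are killed by $Q(\delta)$.
Over $W_{s_0}$ they include all Laurent coefficients of all the sections $e$, so
they generate $E$ there. The subsheaf of $E|_{W_s\times I}$ generated by
$\ker Q(\delta)$ is coherent and stable under the connection. It is thus a
subbundle, and so equals $E$. By Lemma~\ref{lem:split}(i), $E$ is $Q$-split on
$W_s\times\bD_{[\mu^2\alpha,\beta/\mu^2]}$. Since $\mu$ is independent of
$\alpha$, we may let $\alpha\to0$.
\end{proof}

\begin{prop}\label{prop:algebraic}
A connection on $X^{\an}$ is bounded with exponents in $\Sigma$ if and only if
it is the analytification of a regular connection with exponents in $\Sigma$.
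\end{prop}

\begin{proof}
A regular connection is bounded by Corollary~\ref{cor:regular}. If its formal
exponents lie in $\Sigma$, then it is split near the points at infinity of every
curve, by Lemma~\ref{lem:split}(ii). This gives one implication.

For the converse, we first prove a local statement. Let $V$ be smooth, connected
and without boundary. Let $E$ be a bounded connection on $V\times(\bD_1^*)^r$,
with exponents in $\Sigma$ on all coordinate punctured discs through classical
points. We claim that on some $V\times(\bD_\beta^*)^r$, it is the pullback of a
connection $N$ on $V$, with $\delta_i=z_i\partial_i+\varrho_i$ for commuting
horizontal endomorphisms $\varrho_i$ with eigenvalues in $\Sigma_0$.

Put $W=V\times\{0<|z|<1\}^{r-1}$. The splittings of Lemma~\ref{lem:hartogs}
define a logarithmic extension of $E$ to $W\times\bD_1$. Its residue is
horizontal, so it is killed by a single $Q$. The radius in
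Lemma~\ref{lem:split}(ii) depends only on $Q$ and $c_0$. Hence $E$ is split on
$W\times\bD_\beta^*$ for one $\beta$. The resulting connection on $W$ is
isomorphic to the restriction of $E$ to a slice $z_r=a$, with $a\in k$. It
satisfies the hypotheses for $r-1$, so by induction it is pulled back from some
$N$. The endomorphism $\varrho_r$ commutes with $\delta_1,\dots,\delta_{r-1}$,
and so preserves $N$. This proves the claim.

Now let $E$ be bounded on $X^{\an}$ with exponents in $\Sigma$. Choose a smooth
compactification $\overline X$ with strict normal crossings boundary. Using
algebraic \'etale coordinates and \cite[Theorem~1.18]{Ki}, every boundary point
has a neighbourhood which is the product of a polydisc with an open subset $V$
of its boundary stratum. The coordinate punctured discs are branches of
algebraic curves. So the claim gives local logarithmic extensions whose residues
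have eigenvalues in $\Sigma_0$. Two such extensions agree along the smooth locus
of the boundary, by Lemma~\ref{lem:split}(ii) and uniqueness of splittings. They
then agree everywhere, since analytic functions extend across subvarieties of
codimension two. We obtain a logarithmic connection on $\overline X^{\an}$,
which is algebraic by GAGA. Its exponents along curves are integral combinations
of elements of $\Sigma_0$.
\end{proof}

\section{The Riemann--Hilbert correspondence}

\subsection{The solution functor}

Let $\cP$ be the sheaf-theoretic inverse image of $\cO_{X^{\an}\times X^{\an}}$
under the diagonal, on $X^{\an}_{\et}$. We let the inverse image of the
algebraic sheaf $\cD_X$ act through the first factor, and $\cD_{X^{\an}}$
through the second. Define
\[
  \cS(M):=R\shHom_{\cD_X}(M,\cP)\in D^b(\cD_{X^{\an}}),\qquad
  \Sol(M):=\Phi(\cS(M)).
\]
Both functors commute with \'etale restriction. For a connection $E$, the Cauchy
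theorem shows that restriction to the diagonal identifies $\cS(E)$ with
$E^{\vee,\an}$.

\subsection{Constructibility}

\begin{prop}\label{prop:open}
Let $j\colon U\to X$ be an open immersion and let $M\in D^b_\Sigma(\cD_U)$. Then
$\cS(j_+M)=j_!\cS(M)$, and hence $\Sol(j_+M)=j_!\Sol(M)$.
\end{prop}

\begin{proof}
We show that the stalk at a geometric point $x$ outside $U^{\an}$ vanishes. By
Mayer--Vietoris, we may assume that $X$ is affine and $U=\{f\neq0\}$. View $f$
as a function of the first variable. The stalk $\cP_x$ is the filtered colimit
of the rings $B=\cO(W)$, for affinoid \'etale neighbourhoods $W$ of $(x,x)$. The
subsets $\{|f|\leq\epsilon\}$ of $W$ are again such neighbourhoods. So $\cP_x$
is also the colimit of the $B\{z\}/(z-f)$.

Let $i\colon X\to X\times\bA^1$ be the graph of $f$. Since $z-f$ acts
injectively on $B\{z\}$, we have $B\{z\}/(z-f)=i^!B\{z\}[1]$. Adjunction gives
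\[
  R\Hom_{\cD(X)}\bigl(j_+M,B\{z\}/(z-f)\bigr)
  =R\Hom_{\cD(X\times\bA^1)}\bigl(i_+j_+M,B\{z\}\bigr)[1].
\]
This vanishes by Lemma~\ref{lem:clark}, because $z$ acts bijectively on the
cohomology of $i_+j_+M$. The complex $j_+M$ is perfect, so we may pass to the
colimit.
\end{proof}

\begin{thm}\label{thm:constructible}
Let $M\in D^b_\Sigma(\cD_X)$. Then $\cS(M)$ and $\Sol(M)$ are constructible for
every stratification adapted to $M$. For each stratum $\iota\colon S\to X$,
\begin{equation}\label{eq:stalk}
  E_S\bigl(H^i\Sol(M)\bigr)\cong\bigl(H^{-i}L\iota^*M\bigr)^{\vee,\an}.
\end{equation}
\end{thm}

\begin{proof}
Shrink $X$ so that $S$ is closed, with ideal $I$ and open complement $j$. Apply
Proposition~\ref{prop:open} to the triangle $\iota_+\iota^!M\to M\to j_+j^*M$.
Together with adjunction, this gives
\[
  \cS(M)_S=\cS(\iota_+\iota^!M)=R\shHom_{\cD_S}(L\iota^*M,\cP/I\cP),
\]
where $I$ acts through the first variable. The sheaf $\cP/I\cP$ consists of
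germs of functions on $S^{\an}\times X^{\an}$ along the diagonal copy of
$S^{\an}$. Locally, choose an analytic retraction $r$ of $X^{\an}$ onto
$S^{\an}$. Its graph is a section of the second projection, and contains that
diagonal. For a connection $E$ on $S$, the Cauchy theorem along this section
gives
\[
  R\shHom_{\cD_S}(E,\cP/I\cP)\cong(r^*E^{\vee,\an})_S.
\]
Restriction of the second variable to $S^{\an}$ identifies the pullback of this
module to $S^{\an}$ with $\cS(E)=E^{\vee,\an}$, independently of $r$. Apply this
to the cohomology modules of $L\iota^*M$, and use
Lemma~\ref{lem:Phi-constructible}.
\end{proof}

\subsection{Full faithfulness}

\begin{lem}\label{lem:comparison}
For $M\in D^b_\Sigma(\cD_X)$, we have
\[
  R\Hom_{\cD_X}(M,\cO_X)\isomap
  R\Gamma\bigl(X^{\an},R\shHom_{\cD_X}(M,\cO_{X^{\an}})\bigr).
\]
\end{lem}

\begin{proof}
The right side may be computed in the analytic topology, since the complex is
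locally represented by coherent sheaves. By Mayer--Vietoris we may assume that
$X$ is affine. By adjunction for a closed embedding, we may assume that
$X=\bA^n$. Let $j\colon\bA^n\to\bP^n$ have complement $H$.

The left side is $R\Hom_{\cD_{\bP^n}}(j_+M,\cO(*H))$. Resolve $j_+M$ by finite
sums of modules $\cD\otimes\cO(-m)$. Then GAGA allows us to replace $\cO(*H)$ by
the analytic sheaf $\cO^{\an}(*H)$. The right side is obtained in the same way
from $Rj_*\cO^{\an}=j_*\cO^{\an}$. The quotient $j_*\cO^{\an}/\cO^{\an}(*H)$ is
supported on $H$. Its stalks are filtered colimits of modules
$B\{z^{\pm1}\}/B\{z\}[1/z]$, where $B$ is the ring of functions on an affinoid
in a standard chart of $H$. We conclude by Lemma~\ref{lem:clark}.
\end{proof}

\begin{thm}\label{thm:ff}
For all $M,N\in D^b_\Sigma(\cD_X)$, we have
\[
  R\Hom_{\cD_X}(M,N)\isomap R\Hom_\bB(\Sol N,\Sol M).
\]
\end{thm}

\begin{proof}
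Call $N$ \emph{good} if the map is an isomorphism for all $M$, and remains so
after every \'etale restriction. Good objects form a triangulated subcategory.
Both sides satisfy \'etale descent, so goodness is local for the \'etale
topology of $X$.

Let $N=E$ be a connection. The Cauchy theorem in the second variable shows that
evaluation gives $E^{\an}\isomap R\shHom_{\cD_{X^{\an}}}(\cS E,\cP)$. By
tensor--Hom adjunction,
\[
  R\Hom_{\cD_{X^{\an}}}(\cS E,\cS M)
  =R\Gamma\bigl(X^{\an},R\shHom_{\cD_X}(M,E^{\an})\bigr),
\]
and the map from $R\Hom_{\cD_X}(M,E)$ is induced by $E\to E^{\an}$. It is an
isomorphism by Lemma~\ref{lem:comparison} for $M\otimes E^\vee$. Applying $\Phi$
gives a further isomorphism, by Theorem~\ref{thm:constructible} and
Lemmas~\ref{lem:Phi} and~\ref{lem:Phi-constructible}. So $E$ is good.

If $N$ is good on an open subset $j\colon U\to X$, then $j_+N$ is good. Indeed,
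by Proposition~\ref{prop:open}, restriction to $U$ is an isomorphism on both
sides.

By d\'evissage, it remains to treat $\iota_+E$, where $\iota\colon S\to X$ is a
smooth closed subvariety and $E$ is a connection with exponents in $\Sigma$.
\'Etale locally there is an algebraic retraction $r\colon X\to S$. Let $j$ be
the complement of $S$. Up to shift, $\iota_+E$ is the cone of
$r^*E\to j_+j^*r^*E$, and both terms are good.
\end{proof}

\subsection{The essential image}

\begin{proof}[Proof of Theorem~\ref{thm:holonomic}]
Full faithfulness and (i) are Theorems~\ref{thm:ff}
and~\ref{thm:constructible}. Choose a stratification adapted to $M$. The
functors $\iota^!$ and $\iota_+$ are left exact. So $M$ lies in degrees $\geq0$
if and only if $H^{-i}L\iota^*M=0$ for all strata $S$ and all
$i>\operatorname{codim}S$. By~\eqref{eq:stalk}, this proves (ii). The complex
$M$ is regular if and only if all the connections $H^iL\iota^*M$ are regular.
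Convergence is preserved by refining the stratification. Thus (iii) follows
from~\eqref{eq:stalk} and Corollary~\ref{cor:regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functor takes values in $D^b_{\conv,\Sigma}(\bB)$, by~\eqref{eq:stalk} and
Propositions~\ref{prop:reg-conv} and~\ref{prop:algebraic}. It is fully faithful,
so its essential image is a triangulated subcategory of $D(\bB)$.

Every object of $D^b_{\conv,\Sigma}(\bB)$ is a finite successive extension of
shifts of sheaves $\cF_S$, where $\cF$ is lisse along $\iota\colon S\to X$ and
induces a convergent local system with exponents in $\Sigma$. By
Propositions~\ref{prop:conv-bounded} and~\ref{prop:algebraic}, we have
$E_S(\cF)\cong E^{\vee,\an}$ for a regular connection $E$ on $S$ with exponents
in $\Sigma$. By Proposition~\ref{prop:open} and~\eqref{eq:stalk}, the complex
$\cG=\Sol(\iota_+E)[\operatorname{codim}S]$ is a sheaf, lisse along $S$, with
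$\cG=\cG_S$ and $E_S(\cG)\cong E^{\vee,\an}$. Hence $\cF_S\cong\cG$ lies in the
image.
\end{proof}

\section{Application: de Rham local systems without lattices}

A $\bQ_p$-local system is a locally free $\widehat\bQ_p$-module of finite rank
on the pro-\'etale site. Let $\bL$ be de Rham and put $E=D_{\dR}(\bL)$. Then
$\bL\otimes\bB_{\dR}\cong L(E)[1/t]$ by \cite[\S7 and Definition~8.3]{Sch}.

\begin{lem}\label{lem:Qp-convergent}
The local system $\Phi(E)$ is convergent, with $q=0$.
\end{lem}

\begin{proof}
Let $x$ be an $F$-valued point. As $G_F$ is compact, $\bL_x$ contains a stable
$\bZ_p$-lattice $T$. We claim that every $B_{\dR}^+$-lattice in
$T\otimes B_{\dR}$ is spanned by a basis of $T\otimes\Ainf[1/\xi]$. This holds
for the lattices $\xi^{-m}T\otimes B_{\dR}^+$, so it suffices to pass to a
sublattice of colength one. Such a sublattice is given by a hyperplane in
$C_F^n$. An element of $\GL_n(\cO_{C_F})$ moves it to a coordinate hyperplane.
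Lift that element to $\GL_n(\Ainf)$, and multiply one basis vector by $\xi$.
This proves the claim.

Choose such a basis for $L(E)_x$. Since $\Ainf[1/\xi]\cap B_{\dR}^+=\Ainf$, its
$\Ainf$-span is $L(E)_x\cap(T\otimes\Ainf[1/\xi])$, which is $G_F$-stable.
\end{proof}

To find the exponents, we use two results.
\begin{enumerate}
\item[(M1)] For a de Rham $\bQ_p$-local system on a smooth rigid-analytic
variety, every point has a neighbourhood with a finite \'etale cover on which
the local system is semistable at all classical points. See
\cite[Theorem~5.1]{DMY} for curves and \cite[Theorem~1.4]{Du} in general.
\item[(M2)] A $\bZ_p$-local system on the generic fibre of a semistable formal
scheme which is semistable at all classical points is associated with a locally
free logarithmic $F$-isocrystal on the special fibre \cite[Theorem~1.1]{GY}.
\end{enumerate}

\begin{lem}\label{lem:rational}
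Let $\bL$ be a de Rham $\bQ_p$-local system on a punctured disc. Then the
bounded connection $E=D_{\dR}(\bL)$ has exponents in $\bQ$.
\end{lem}

\begin{proof}
Shrink the disc so that $E=\bigoplus z^\lambda\otimes E_\lambda$ over $C$, as in
Proposition~\ref{prop:disc}. Let $x$ be the Gauss point of a radius outside
$p^\bQ$, and let $y$ lie above $x$ in a cover as in (M1). After a finite
extension of $k$, the point $y$ lies on the skeleton of a closed annulus on
which $\bL$ has a lattice. It lies in the tube of a node $uv=\varpi$ of a
semistable model of this annulus.

By (M2), $E$ is given there by a logarithmic $F$-isocrystal. On the tube of the
node, it is the restriction to $uv=\varpi$ of a logarithmic connection on the
open unit bidisc, with a Frobenius structure for $(u,v)\mapsto(u^p,v^p)$. This
structure forces the residues to be nilpotent. So the connection is unipotent
near the origin, and hence on the whole bidisc by Dwork's trick. Thus $E$ is
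unipotent near $y$.

We now work over $C$. The completed residue field of $x$ has algebraically
closed residue field, so its finite Galois extensions are solvable. Concentric
open annuli form a basis of neighbourhoods of $x$. On one such annulus, the
semisimplification $E^{\mathrm{ss}}$ is therefore trivialised by a finite
\'etale Galois cover, and corresponds to a faithful representation of a finite
solvable group $G$.

Consider the connections whose simple factors are twists by some $z^\lambda$ of
modules satisfying the Robba condition. This class contains $E^{\mathrm{ss}}$.
It is stable under tensor products, duals, subquotients and pullback along
$z=w^\ell$. If $G\neq1$, it has a character of prime order $\ell$. The
corresponding connection belongs to our class. By \S\ref{ss:annuli}(e) in rank
one, it is $z^a$ for some $a$, and $\ell a\in\bZ$. Pullback along $z=w^\ell$
therefore replaces $G$ by a proper subgroup. By induction, a Kummer cover
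trivialises $E^{\mathrm{ss}}$.

So on our annulus, $E$ is a successive extension of modules $z^a$ with
$a\in\bQ$. We may then take each $\lambda$ rational, and each $E_\lambda$ has an
exponent with rational entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:application}]
By Lemma~\ref{lem:Qp-convergent}, Proposition~\ref{prop:conv-bounded} and
Lemma~\ref{lem:rational}, the connection $D_{\dR}(\bL)$ is bounded with
exponents in $\bQ$. Proposition~\ref{prop:algebraic} gives the algebraic
connection. It is unique by Theorem~\ref{thm:ff}. By
Lemma~\ref{lem:comparison}, its analytic de Rham cohomology equals its algebraic
de Rham cohomology, which is finite-dimensional.
\end{proof}

\appendix

\section{Roots of \texorpdfstring{$b$}{b}-functions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:b}]
Let $\Lambda$ be generated over $R$ by finitely many generators of the holonomic
module $N[1/z]$, and let $b$ be the product of their $b$-functions along $z=0$.
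As $\delta$ is central in $R/zR$, we have $b(\delta)\Lambda\subset z\Lambda$. It
remains to show that the roots lie in $\Sigma$, and for this we may work over
$\overline k$.

For a function $f$ on a smooth affine variety $X$, let
$\Psi_f=\bigoplus_{a\in\overline k/\bZ}\Psi_{f,a}$ be the nearby cycle functor
defined by the $V$-filtration. It is exact on holonomic modules and commutes
with projective direct images. Its nonzero summands record the roots of
$b$-functions along $f$, modulo $\bZ$ and up to sign~\cite{MM}. We prove that
$\Psi_{f,a}(M)=0$ for $M\in D^b_\Sigma(\cD_X)$ and $a\notin\Sigma$, by induction
on the dimension of the support.

We may assume that $M=\iota_+E$, for a connection $E$ on a smooth affine $S$ on
which $f$ is invertible, and we may shrink $S$. We use the theorem of Kedlaya
and Mochizuki~\cite{KeG,Mo} that a meromorphic connection acquires good formal
structure after a projective modification. Combined with a Kawamata covering, it
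gives a finite \'etale cover $S'\to S$ and a smooth variety $Y\supset S'$,
projective over $X$, with the following property. The complement of $S'$ has
strict normal crossings. On the completion $O=\overline k[[y]]$ at any closed
point, where this complement is $y_1\cdots y_r=0$, the meromorphic extension of
$E|_{S'}$ is a successive extension of modules
\[
  O[1/y_1\cdots y_r]\,e^{\phi}y^{\beta},\qquad\beta\in\overline k^r,
\]
with $\phi=0$ or $\phi=\text{unit}\cdot y^{-m}$, $0\neq m\in\bZ_{\geq0}^r$. Put
$m=0$ if $\phi=0$. Restriction to the curves $y_i=z^{w_i}$, for all positive
integers $w_i$, shows that $\beta\in\Sigma^r$.

The module $M$ is a summand of the direct image of this meromorphic extension,
and the $V$-filtration commutes with completion. It therefore suffices to find a
$b$-function with roots in $\Sigma$ for $g=f^se^\phi y^\beta$, for every
$\beta\in\Sigma^r$. Write $f=\text{unit}\cdot y^n$ and $O'=O[y^{-m}]$.

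If $m_i>0$, then $y_i\partial_i\phi$ is a unit times $y^{-m}$. Repeated
application of $y_i\partial_i$ shows that $O'[s]fg\subset\cD[s]fg$; this
inclusion is trivial if $m=0$. If $m_i=0$, then for $h\in O'[s]$ and any
monomial $y^c$,
\[
  \partial_i(y_ihy^cg)\equiv(n_is+\beta_i+c_i+1)\,hy^cg
  \pmod{y_iO'[s]y^cg}.
\]
Iterating gives
\[
  \prod_{i:\,m_i=0}\ \prod_{c=1}^{n_i}(n_is+\beta_i+c)\cdot g
  \ \in\ \cD[s]\,O'fg=\cD[s]fg.
\]
The roots of this polynomial lie in $\Sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} Y.~Andr\'e, \emph{Comparison theorem between algebraic and analytic
de Rham cohomology (with emphasis on the $p$-adic case)}, J. Th\'eor. Nombres
Bordeaux \textbf{16} (2004).

\bibitem{ALRS} J.~Ansch\"utz, A.-C.~Le Bras, J.~E.~Rodr\'iguez Camargo and
P.~Scholze, \emph{Rational analytic prismatization}, arXiv:2610.27918.

\bibitem{ABW} K.~Ardakov, A.~Bode and S.~Wadsley, \emph{D-cap-modules on rigid
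analytic spaces III: weak holonomicity and operations}, Compos. Math.
\textbf{157} (2021).

\bibitem{Ax} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois
action}, J. Algebra \textbf{15} (1970).

\bibitem{Ba} F.~Baldassarri, \emph{Comparaison entre la cohomologie alg\'ebrique
et la cohomologie $p$-adique rigide \`a coefficients dans un module
diff\'erentiel}, I, Invent. Math. \textbf{87} (1987); II, Math. Ann.
\textbf{280} (1988).

\bibitem{Bh} B.~Bhatt, \emph{Algebraic geometry in mixed characteristic},
Proceedings of the ICM 2022.

\bibitem{BB} T.~Bitoun and A.~Bode, \emph{Extending meromorphic connections to
coadmissible D-cap-modules}, J. Reine Angew. Math. \textbf{778} (2021).

\bibitem{BW} A.~Bode and F.~Wiersig, \emph{Gauss--Manin connections extend to
holonomic coadmissible D-cap-modules}, arXiv:2609.34312.

\bibitem{CM} G.~Christol and Z.~Mebkhout, \emph{Sur le th\'eor\`eme de l'indice
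des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. \textbf{146}
(1997).

\bibitem{Cl} D.~N.~Clark, \emph{A note on the $p$-adic convergence of solutions
of linear differential equations}, Proc. Amer. Math. Soc. \textbf{17} (1966).

\bibitem{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points
singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DLLZ} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic
Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc.
\textbf{36} (2023).

\bibitem{DMY} H.~Diao, Y.~S.~Moon and Z.~Yao, \emph{A $p$-adic monodromy theorem
for curves}, arXiv:2609.11106.

\bibitem{Du} H.~Du, \emph{$p$-adic Hodge theory of de Rham local systems, II:
semistable reduction theorem and monodromy}, arXiv:2612.02411.

\bibitem{GY} H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local
systems}, preprint, 2024.

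\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse
sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

\bibitem{Ka75} M.~Kashiwara, \emph{On the maximally overdetermined system of
linear differential equations I}, Publ. RIMS \textbf{10} (1975).

\bibitem{Ka84} M.~Kashiwara, \emph{The Riemann--Hilbert problem for holonomic
systems}, Publ. RIMS \textbf{20} (1984).

\bibitem{Ke07} K.~S.~Kedlaya, \emph{Semistable reduction for overconvergent
$F$-isocrystals I}, Compos. Math. \textbf{143} (2007).

\bibitem{Ke} K.~S.~Kedlaya, \emph{$p$-adic differential equations}, Cambridge
Stud. Adv. Math. 125, Cambridge Univ. Press, 2010.

\bibitem{KeG} K.~S.~Kedlaya, \emph{Good formal structures for flat meromorphic
connections}, I, Duke Math. J. \textbf{154} (2010); II, J. Amer. Math. Soc.
\textbf{24} (2011); III, Pure Appl. Math. Q. \textbf{17} (2021).

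\bibitem{Ke15} K.~S.~Kedlaya, \emph{Local and global structure of connections on
nonarchimedean curves}, Compos. Math. \textbf{151} (2015).

\bibitem{Ki} R.~Kiehl, \emph{Die de Rham Kohomologie algebraischer
Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES
\textbf{33} (1967).

\bibitem{LS} B.~Le Stum, \emph{Constructible isocrystals}, Algebra Number Theory
\textbf{10} (2016).

\bibitem{MM} P.~Maisonobe and Z.~Mebkhout, \emph{Le th\'eor\`eme de comparaison
pour les cycles \'evanescents}, S\'emin. Congr. 8, Soc. Math. France, 2004.

\bibitem{Me} Z.~Mebkhout, \emph{Une \'equivalence de cat\'egories} and \emph{Une
autre \'equivalence de cat\'egories}, Compos. Math. \textbf{51} (1984).

\bibitem{Mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic
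varieties}, Forum Math. Pi \textbf{1} (2013); erratum, ibid. \textbf{4} (2016).

\bibitem{Sh} A.~Shiho, \emph{On logarithmic extension of overconvergent
isocrystals}, Math. Ann. \textbf{348} (2010).

\bibitem{W0} F.~Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert
functor for coadmissible D-cap-modules}, preprint.

\bibitem{WC} F.~Wiersig, \emph{The $p$-adic Cauchy theorem and overconvergent
period sheaves}, arXiv:2606.11707.

\bibitem{W} F.~Wiersig, \emph{A fully faithful $p$-adic Riemann--Hilbert functor
for filtered coherent $\cD$-modules}, arXiv:2609.24123.

\end{thebibliography}

\end{document}
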